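\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\BkS}{\textsc{Basic $k$-Spanner}}
\newcommand{\DkSp}{\textsc{Directed $k$-Spanner}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Nearly Tight Spanner Hardness via Committed Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The greedy algorithm approximates the sparsest $k$-spanner of an undirected graph within the maximum density of a graph of girth greater than $k+1$. This density lies between roughly $n^{4/(3k)}$ and $n^{2/k}$. For constant $k$, the best known hardness of approximation has been subpolynomial. We show that greedy is nearly optimal, assuming that for some constant $C$, 3SAT with $m$ clauses has no randomized $2^{O(m/\log^C m)}$-time algorithm. For every sufficiently large constant $k$, we rule out approximation factor $n^{4/(3k+O(1))}$, and for directed spanners we rule out a fixed polynomial factor. Under the Erd\H{o}s girth conjecture and the nonuniform version of the assumption, the undirected bound becomes $n^{2/(k+O(1))}$, which is tight up to an additive constant in the stretch.

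The first ingredient is a reduction from adaptive constant-query proof verification to spanners. It uses an arbitrary graph of high girth as a black box and retains essentially all of its density as the gap.

The reduction needs a verifier whose error is polynomially small in the proof size. We construct one from a test that binds a prover to a short list of permutations of $K$ points while reading only $O(K)$ bits, although a permutation carries $\Theta(K\log K)$ bits.
\end{abstract}

\section{Introduction}

Except for very small stretch, the best known approximation algorithm for \BkS{} makes no use of the optimum solution. The greedy algorithm of Alth\"ofer, Das, Dobkin, Joseph and Soares~\cite{ADDJS93} returns a $k$-spanner of girth greater than $k+1$. Such a graph has $O(n^{1+1/\lfloor (k+1)/2\rfloor})$ edges, while every spanner of a connected graph has at least $n-1$. Chlamt\'a\v{c}, Dinitz and Krauthgamer~\cite{CDK12} asked what the right approximation ratio is for constant $k$, and whether LP hierarchies could beat this argument. The strongest known hardness, due to Dinitz, Kortsarz and Raz~\cite{DKR16}, is $2^{(\log^{1-\eps}n)/k}$. It does not even exclude an $n^\eps$-approximation for every $\eps>0$.

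We prove that little can be gained over greedy, under the following worst-case assumption.

\begin{hypothesis}\label{hyp}
There is a constant $C$ such that no randomized algorithm decides 3SAT instances with $m$ clauses in time $2^{O(m/\log^C m)}$.
\end{hypothesis}

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp}. There is a constant $A$ such that, for every fixed $k\ge A$, no polynomial-time algorithm approximates \BkS{} within factor $n^{4/(3k+A)}$, or \DkSp{} within factor $n^{1/A}$.
\end{theorem}

\paragraph{Graphs of high girth.}
The constant $4/3$ comes from the densest known graphs of high girth~\cite{LUW95}, and denser graphs would improve it automatically. Call $\beta$ \emph{achievable for $k$} if for every $D$ there is a graph with girth greater than $k+1$, average degree at least $D$, and $O_k(D^\beta)$ vertices. If such a family is extremal, then greedy is an $O(n^{1/\beta})$-approximation.

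\begin{theorem}\label{thm:girth}
Assume that Hypothesis~\ref{hyp} holds also for nonuniform algorithms. There is a constant $A$ such that, for every fixed $k\ge A$ and every $\beta$ achievable for $k$, no polynomial-time algorithm approximates \BkS{} within factor $n^{1/(\beta+A)}$.
\end{theorem}

The girth conjecture of Erd\H{o}s~\cite{Erd64} says that $\beta=\lfloor (k+1)/2\rfloor$ is achievable. In that case the optimal approximation ratio is $n^{2/(k+O(1))}$. If the stretch may grow slowly, a standard assumption suffices.

\begin{theorem}\label{thm:growing}
Fix $0<\eps<1$. Unless $\mathrm{NP}$ has randomized quasi-polynomial-time algorithms, no polynomial-time algorithm approximates \BkS{} within factor $n^{(4/3-\eps)/k}$ on all inputs $(G,k)$ with $k\le\log^\eps n$.
\end{theorem}

\paragraph{The hypothesis.}
The Exponential Time Hypothesis was recently refuted~\cite{Ope26}, by an algorithm that saves a factor of about $\sqrt{\log m}$ in the exponent. Hypotheses of the form above were proposed by Li, and remain open for $C>1/2$; see~\cite[Section~1.2]{MIT26}. We need just one value of $C$, however large. Hypothesis~\ref{hyp} is stronger than Weak ETH, which excludes only running times $2^{m^{1-\eps}}$, and we do not know how to prove Theorem~\ref{thm:main} from Weak ETH.

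\paragraph{Basic terminology.}
A \emph{$k$-spanner} of an unweighted graph $G$ is a subgraph in which the endpoints of each edge of $G$ are joined by a path with at most $k$ edges. \BkS{} asks for one with the fewest edges, and \DkSp{} is the same problem for digraphs. We write $n$ for the number of vertices of $G$, $\dist$ for Hamming distance, and $\Ent$ for entropy. Bit strings are added modulo $2$. The \emph{density} of a subset is its measure under the uniform distribution.

\subsection{Verifiers as paths}

Earlier hardness proofs for spanners encode a two-query PCP, with one answer at each end of a spanning path. We use the interior of the path as well. A path of length $k$ can carry out a run of a verifier with about $k/8$ queries, and these queries may be adaptive. The one extra property we need is \emph{smoothness}: whatever the proof says, each query is uniformly distributed. A graph of high girth is multiplied into the construction once, and the remaining overhead is essentially independent of $k$. This is why the exponent in Theorem~\ref{thm:girth} loses only an additive constant.

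\subsection{Polynomially small error}

For constant $k$ we need a verifier with constantly many queries whose error is $N^{-\Omega(1)}$, where $N$ bounds the proof length, the alphabet size and the number of random strings. With $N$ polynomial in the input length, this is the regime of the sliding scale conjecture~\cite{BGLR93}. Hypothesis~\ref{hyp} lets us take $N$ as large as $2^{m/\log^C m}$. Parallel repetition does not help even then, since it raises the size and the error to the same power. We construct such a verifier directly, and adaptivity plays a central role.

\subsection{Related work}

Kortsarz~\cite{Kor01} and Elkin and Peleg~\cite{EP07} introduced the reductions from Label Cover to spanners, and~\cite{DKR16} supplied the girth needed in the basic case. Dinitz and Zhang~\cite{DZ16} gave an integrality gap for the flow LP that is close to the greedy bound, and Dinitz, Nazari and Zhang~\cite{DNZ20} proved polynomial gaps for the Lasserre hierarchy. On the algorithmic side, $\tilde O(n^{1/3})$-approximations are known for $k=3,4$~\cite{BBMRY13,DZ16}, and an $\tilde O(\sqrt n)$-approximation for directed spanners~\cite{BBMRY13}. Polynomial-size PCPs are known with constantly many queries and error $2^{-\log^{1-\eps}N}$~\cite{DFKRS11}, and with $\mathrm{poly}(\log\log N)$ queries and polynomially small error~\cite{DHK15}.

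Several ideas are borrowed. Cygan et al.~\cite{CFG17} gain a logarithmic factor in exact hardness by describing a solution through a histogram and a permutation. Guruswami et al.~\cite{GLRSW24} run many proofs of proximity in parallel on the same queries. Unique paths in butterfly networks appear in the spanner reductions of~\cite{BGJRW09}. Masking intermediate states, and opening a commitment at a few places, are adapted from Kilian~\cite{Kil88,Kil92}, although our commitments are information-theoretic. The conditioning step in Lemma~\ref{lem:product} is in the spirit of~\cite{Raz98,BRS11}.

\subsection{Outline}

Section~\ref{sec:overview} is an informal overview. Section~\ref{sec:verifiers} defines smooth verifiers, and Section~\ref{sec:reduction} gives the reduction and derives the three theorems. Section~\ref{sec:structure} builds the verifier for 3SAT from a commitment scheme. The scheme is described in Section~\ref{sec:details} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:discussion} lists open problems, and the appendices derive two consequences of standard PCP tools.

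\section{Overview of our approach}\label{sec:overview}

\subsection{Overview of the reduction}

The graph has layers $0,\dots,k$, and \emph{demand edges} join layer $0$ to layer $k$. Each demand is assigned a random string of the verifier, and its short detours are exactly the accepting runs on that string. A run alternates between \emph{table edges}, which choose an answer at an address, and \emph{logic edges}, which compute the next address.

Logic edges are shared by so many demands that a spanner can afford all of them. Table edges are shared among demands with different random strings. An honest solution buys one answer per address, and each edge bought serves $D$ demands on average. For an unsatisfiable formula, a spanner must buy nearly $D$ answers per address, or else buy many demand edges. A graph of high girth and density $D$ keeps demand edges from spanning one another.

\subsection{Overview of the verifier}

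The basic table is $x\mapsto x\circ\pi$, where $x\in\bits^K$ and $\pi$ permutes $[K]$. Its addresses and answers have $K$ bits, but it stores about $K\log K$ bits. We test it in the regime of acceptance probability $2^{-\delta K}$. The test forces the table to nearly preserve all distances within a dense subset of the cube, and we show that such a map is close to a coordinate permutation.

Now suppose that $t$ nodes each hold a polynomial from a set of at most $\sqrt t$ possibilities. The sorted sequence of these polynomials is described by a short histogram, which the verifier reads in full. The prover commits to the sorting permutation. The verifier can then evaluate the sorted polynomials itself, and use the permutation to deliver the values to the nodes. Hence it can evaluate $t$ univariate polynomials without reading their coefficients. A line-versus-point test extends this to multivariate polynomials, so that each node can hold any polylogarithmic number of bits. This is enough to absorb the overhead of a quasi-linear PCP.

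\section{Smooth verifiers}\label{sec:verifiers}

\begin{definition}
A \emph{$q$-query verifier} has a finite set $\mathcal R$ of coins, finite address sets $X_1,\dots,X_q$, and an alphabet $\Sigma$ consisting of all bit strings of some length. It is given tables $T_i:X_i\to\Sigma$ and picks $r\in\mathcal R$ uniformly. For $i=1,\dots,q$ it computes an address $p_i\in X_i$ from $r,a_1,\dots,a_{i-1}$ and reads $a_i=T_i(p_i)$. It then accepts or rejects. Its \emph{width} is the logarithm of the largest of $|\mathcal R|,|X_i|,|\Sigma|$, and its \emph{value} is its maximum acceptance probability. It is \emph{smooth} if, for every choice of tables, each $p_i$ is uniform in $X_i$.
\end{definition}

A \emph{run} on coins $r$ is a sequence $(p_1,a_1,\dots,p_q,a_q)$ in which the addresses are computed by this rule. The next theorem is proved in Sections~\ref{sec:structure}--\ref{sec:analysis}.

\begin{theorem}\label{thm:pcp}
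There is an absolute constant $q$ such that for every $C$ there is $\delta>0$ with the following property. Given a 3CNF formula with $m$ clauses, $m$ sufficiently large, one can construct in time $2^{O(\ell)}$ a smooth $q$-query verifier of width at most $\ell$, for some $\sqrt m\le\ell\le m/\log^C m$. Its value is $1$ if the formula is satisfiable and at most $2^{-\delta\ell}$ otherwise.
\end{theorem}

A path in a graph remembers only its current vertex, so we move the verifier's memory into the address. Call a smooth verifier \emph{normal} if all address sets equal one set $X$, and $a_1,\dots,a_{i-1}$ can be computed from $(r,p_i)$.

\begin{lemma}\label{lem:normal}
A smooth $q$-query verifier can be made normal without changing its value. Its width grows by a factor $O(q^2)$.
\end{lemma}
\begin{proof}
Let $X=\Sigma^q\times X_1\times\dots\times X_q$. In the new $i$th address, the $X_i$ component is the old address, and the other $X_j$ components are fresh uniform fillers. The first component is the masked history $(a_1,\dots,a_{i-1},0,\dots,0)+\theta_i$, for a fresh uniform $\theta_i\in\Sigma^q$. Tables may ignore the new components, so the value does not decrease.

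Fix arbitrary new tables. For fixed old coins and fillers, the map from $(\theta_1,\dots,\theta_q)$ to the $q$ masked histories is triangular, hence bijective. Thus the old coins, fillers and masked histories are independent and uniform. Conditioned on the last two, we are running the old verifier on fixed tables. This proves smoothness and shows that the value does not increase.
\end{proof}

A spanner may buy several answers at one address. Call a normal verifier \emph{$\Lambda$-list-sound} if the following holds for all lists $L_i(p)\subseteq\Sigma$ with $\sum_{i,p}|L_i(p)|\le\Lambda|X|$: at most a quarter of the coins have an accepting run with $a_i\in L_i(p_i)$ for all $i$.

\begin{lemma}\label{lem:lists}
A normal $q$-query verifier of value at most $s\le 1/8$ is $\Lambda$-list-sound for $\Lambda=\lambda/(8q)$, where $\lambda=\lfloor(8s)^{-1/2^q}\rfloor$.
\end{lemma}
\begin{proof}
Put $\lambda_i=\lambda^{2^{i-1}}$, so that $\lambda_1\cdots\lambda_{i-1}=\lambda_i/\lambda$. Call $p$ \emph{heavy at step $i$} if $|L_i(p)|>\lambda_i$. At most a $\Lambda/\lambda_i$ fraction of the addresses are heavy at step $i$. For $j\le\lambda_i$, let $T_i^j(p)$ be the $j$th element of $L_i(p)$, or a default symbol if there is none.

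An accepting run from the lists that has no heavy address is a run on one of the $\lambda_1\cdots\lambda_q$ tuples $(T_1^{j_1},\dots,T_q^{j_q})$. Such a run exists with probability at most $\lambda^{2^q}s\le1/8$. If the first heavy address occurs at step $i$, then it is reached using one of the $\lambda_i/\lambda$ tuples $(T_1^{j_1},\dots,T_{i-1}^{j_{i-1}})$. By smoothness, this has probability at most $(\lambda_i/\lambda)(\Lambda/\lambda_i)=1/(8q)$. Summing over $i$ completes the proof.
\end{proof}

\section{Reduction of smooth verification to spanners}\label{sec:reduction}

\begin{theorem}\label{thm:reduction}
Let $V$ be a normal $q$-query verifier of width at most $\log N$. Let $k\ge8q+8$, let $\Lambda\ge4$, and let $D\ge4\Lambda\ln(eqN)$ be an integer. Let $G_0$ be a bipartite graph with $\nu$ vertices, $D\nu$ edges, and girth greater than $k+1$. In randomized time polynomial in $k\nu(DN)^q$ one can construct a number $B\le\nu(DN^2)^{2q+1}$ and a graph $G$ with at most $2kB$ vertices, such that:
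\begin{enumerate}
\item if $V$ has value $1$, then $G$ has a $k$-spanner with at most $2kB$ edges;
\item if $V$ is $\Lambda$-list-sound, then with probability at least $0.9$ every $k$-spanner of $G$ has at least $\Lambda B/4$ edges.
\end{enumerate}
The same holds for directed spanners with no condition on the girth of $G_0$.
\end{theorem}

\subsection{The graph}

Put $Q=D|X|$ and $Y=D|X||\Sigma|$. A \emph{demand} is a pair $\omega=(e,\xi)$. Here $e=gg'$ is an edge of $G_0$ with left endpoint $g$, and $\xi=(\xi_1,\dots,\xi_{2q+1})$ has its odd coordinates in $[Y]$ and its even coordinates in $[Q]$. Let $\Omega$ be the set of demands, and let $B=|\Omega|/D=\nu Q^qY^{q+1}$. For each value of $(e,\xi_2,\xi_4,\dots,\xi_{2q})$ choose independent uniform coins of $V$, and write $r(\omega)$ for the coins this assigns to $\omega$.

\paragraph{Sites.}
Each demand has \emph{sites} $v_0(\omega),\dots,v_{2q+1}(\omega)$, obtained by forgetting part of $\omega$:
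\begin{align*}
v_0(\omega)&=(g,\ \xi\text{ with }\xi_1\text{ erased}),\\
v_j(\omega)&=(e,\ \xi\text{ with }\xi_j,\xi_{j+1}\text{ erased})\qquad(1\le j\le 2q),\\
v_{2q+1}(\omega)&=(g',\ \xi\text{ with }\xi_{2q+1}\text{ erased}).
\end{align*}
Demands share a site when its index and its data coincide. A site of index $0$ or $2q+1$ is a single vertex of $G$. For $1\le i\le q$, a site of index $2i-1$ has a vertex for each $p\in X$, and a site of index $2i$ has a vertex for each $(p,a)\in X\times\Sigma$. A site of index $2i$ also has a \emph{hub}, adjacent to all its other vertices.

\paragraph{Links.}
The $j$th \emph{link} of $\omega$ is the pair $(v_{j-1}(\omega),v_j(\omega))$. It determines all of $\omega$ except $\xi_j$. A link of index $2i$ contains the \emph{table edges} from $p$ to $(p,a)$, for all $p$ and $a$. A link of odd index determines $r=r(\omega)$, and contains the following \emph{logic edges}.
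\begin{itemize}
\item Link $1$ joins $v_0(\omega)$ to the first address on coins $r$.
\item For $1\le i<q$, link $2i+1$ joins each $(p,a)$ to the address that $V$ computes next, on coins $r$, after reading $a$ at its $i$th address $p$. This is well defined because $V$ is normal.
\item Link $2q+1$ joins $(p,a)$ to $v_{2q+1}(\omega)$ if $V$ accepts after reading $a$ at its last address $p$.
\end{itemize}
If $p$ cannot occur at that step on coins $r$, then $(p,a)$ gets no edge in the link.

\paragraph{Terminals.}
Let $k'=\lceil k/2\rceil$, and place the sites of index $j$ in layer $k'-(2q+1)+j$. The \emph{terminals} of $\omega$ are $s(\omega)=(g,\xi)$ in layer $0$ and $t(\omega)=(g',\xi)$ in layer $k$. They are joined by a \emph{demand edge}. Each terminal $s(\omega)$ has one private path to $v_0(\omega)$, and each terminal $t(\omega)$ has one private path from $v_{2q+1}(\omega)$. These paths advance one layer per edge. Since $k\ge8q+8$, each has more than $k/4$ edges.

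In the directed version, hub edges go both ways and all other edges point to the higher layer.

\subsection{Completeness and soundness}

\begin{lemma}\label{lem:paths}
A simple path from $s(\omega)$ to $t(\omega)$ with at most $k$ edges is either the demand edge, or passes through the sites of $\omega$ in order and spells an accepting run on coins $r(\omega)$.
\end{lemma}
\begin{proof}
Cut the path at its terminals. Each piece is a demand edge or a \emph{trip}, which starts and ends with an entire private path. A trip has more than $k/2$ edges, so there is at most one. Demand edges preserve $\xi$, and those with a given $\xi$ form a copy of $G_0$. If there is no trip, the girth condition therefore forces the path to be the demand edge.

Otherwise both ends of the trip have the same $\xi$ as $\omega$. Associate with each vertex below layer $k'$ the left vertex $g$ of $G_0$ that it records (possibly as an endpoint of $e$), and with every other vertex the right vertex $g'$ that it records. Along a trip, this vertex of $G_0$ changes only between layers $k'-1$ and $k'$. The two ends of the trip are distinct, so it must use an edge between these layers. Its length is then at least $2k'$, $2(k-k'+1)$ or $k$, according as both ends are in layer $0$, both are in layer $k$, or one is in each. All three numbers are at least $k$. So the trip is the whole path, and every edge advances one layer. In the directed version this conclusion is immediate, since terminals are sources or sinks.

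Let $u_0=v_0(\omega),u_1,\dots,u_{2q+1}=v_{2q+1}(\omega)$ be the sites visited. Consecutive sites agree on the data they both retain. For $1\le j\le 2q$, the coordinates of $u_j$ with index above $j+1$ are retained by $u_0,\dots,u_j$, and those with index below $j$ are retained by $u_j,\dots,u_{2q+1}$. They therefore agree with $\xi$. The edge of $G_0$ common to $u_1,\dots,u_{2q}$ has endpoints $g$ and $g'$, so it is $e$. Hence $u_j=v_j(\omega)$ for all $j$, and the logic edges force an accepting run on $r(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
There are at most $B$ terminals. The sites of any one index contain at most $B$ vertices other than hubs, and there are at most $qB$ hubs. So $G$ has at most $(k+3q+2)B\le2kB$ vertices.

Suppose that tables $T_i$ are always accepted. Delete all demand edges, and in links of index $2i$ keep only the edges from $p$ to $(p,T_i(p))$. Each demand edge is spanned by its accepting run. Each deleted table edge is spanned by the path from $p$ through $(p,T_i(p))$ and the hub to $(p,a)$. We have kept at most $kB$ edges on private paths, at most $qB$ hub edges, at most $(q+1)(|\Omega|/Y)|X||\Sigma|=(q+1)B$ logic edges, and $q(|\Omega|/Q)|X|=qB$ table edges. The total is at most $2kB$.

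Now suppose that $V$ is $\Lambda$-list-sound. Fixing the odd coordinates of $\xi$ defines a \emph{slice}. Each demand edge and each table edge belongs to exactly one slice, and all slices are identical, including their coins. A slice has $DB'$ demands with independent coins, where $B'=\nu Q^q$, and it has $q|\Sigma|B'$ table edges.

Fix a set $S$ of at most $\Lambda B'/4$ table edges in a slice. Say that $S$ \emph{serves} $\omega$ if, in the links of $\omega$, it contains the table edges of an accepting run on $r(\omega)$. Each link of even index belongs to $Q$ demands. So the links of a random demand contain on average at most $|S|Q/(DB')\le\Lambda|X|/4$ edges of $S$, and at most a quarter of the demands see more than $\Lambda|X|$. Every other demand is served with probability at most $1/4$. By Hoeffding's inequality, $S$ serves more than three quarters of the demands with probability at most $e^{-DB'/8}$.

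The number of sets $S$ is at most $(eq|\Sigma|)^{\Lambda B'/4}\le e^{DB'/16}$. Thus with probability at least $1-e^{-DB'/16}\ge0.9$, none serves more than three quarters of the demands. By Lemma~\ref{lem:paths}, every spanner then contains, in each slice, more than $\Lambda B'/4$ table edges or at least $DB'/4\ge\Lambda B'/4$ demand edges. Summing over the slices gives $\Lambda B/4$.
\end{proof}

\subsection{The hardness results}

We use the graphs of Lazebnik, Ustimenko and Woldar~\cite{LUW95}. For odd $j\ge3$ and a prime power $P$, they give an explicit $P$-regular bipartite graph with girth at least $j+5$ and at most $2P^{j-\lfloor(j+2)/4\rfloor+1}$ vertices. Take $j\in\{k-3,k-2\}$ and $P=2D$, with $D$ a power of two. This gives a graph $G_0$ as in Theorem~\ref{thm:reduction}, with $\nu\le2(2D)^{3k/4}$, in time $D^{O(k)}$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:girth}]
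Apply Theorem~\ref{thm:pcp} with the constant $C$ of the hypothesis, followed by Lemmas~\ref{lem:normal} and~\ref{lem:lists}. We obtain a normal verifier with $N=2^{O(\ell)}$. It has value $1$ if the formula is satisfiable, and is $\Lambda$-list-sound otherwise, where $\Lambda=2^{\Theta(\ell)}$. The implied constants depend only on $C$. Let $D$ be the least power of two above $4\Lambda\ln(eqN)$, so that $D=\Lambda^{1+o(1)}$.

Suppose that $G_0$ has $O_k(D^\beta)$ vertices, and fix $k\ge 8q+8$. Theorem~\ref{thm:reduction} gives a graph with $n\le\Lambda^{\beta+A'}$ vertices for large $m$, where $A'$ depends only on $C$. The gap is $\Lambda/(8k)>n^{1/(\beta+A'+1)}$. A polynomial-time algorithm with the latter ratio would thus decide the formula in time $2^{O(\ell)}\le2^{O(m/\log^Cm)}$.

For Theorem~\ref{thm:main}, use the graphs above with $\beta=3k/4$ in the undirected case, and $K_{2D,2D}$ with $\beta=1$ in the directed case. For Theorem~\ref{thm:girth}, take a graph of average degree at least $4D$ from the achievable family, and supply as advice a spanning bipartite subgraph with exactly $D\nu$ edges.
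\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
The $j$-fold repetition~\cite{Raz98} of the regular clause--variable game~\cite{Fei98} is a smooth two-query verifier with $N=m^{O(j)}$, whose value is either $1$ or $2^{-\Omega(j)}$. Take $j=\lceil\log^{3/\eps}m\rceil$ and $k=\lceil\log^2m\rceil$, and proceed as above. Now $\Lambda=2^{\Theta(j)}$, $D=\Lambda^{1+o(1)}$ and $N=\Lambda^{o(k)}$. Hence $\Lambda\le n\le\Lambda^{(3/4+o(1))k}$, which is quasi-polynomial in $m$, and $k\le\log^\eps n$. The gap is $\Lambda^{1-o(1)}>n^{(4/3-\eps)/k}$.
\end{proof}

\section{Structure of the verifier for 3SAT}\label{sec:structure}

From now on $m$ tends to infinity, $b=\lceil\log^{1/4}m\rceil$, and $\F$ is the field of size $2^b$. There are $t\ge\sqrt m$ \emph{nodes}, and a degree bound $d=O(b)$. We will use that
\begin{equation}\label{eq:params}
|\F|^{d+1}\le\sqrt t,\qquad b^{O(1)}=|\F|^{o(1)},\qquad 2^{O(t)}=|\F|^{o(t)}.
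\end{equation}
A probability is \emph{negligible} if it is at most $|\F|^{-\delta t}$ for all large $m$, where $\delta>0$ depends only on the constants fixed so far.

\subsection{A simplified goal}

Consider a set of \emph{objects} and a set of \emph{claims}, with a notion of a claim being \emph{$\eps$-true} of an object. We call a claim \emph{true} if it is $0$-true.

\begin{definition}
A \emph{commitment scheme} is a verifier of width $O(bt)$ that takes a claim as input and is smooth for every claim. Its coin and address sets do not depend on the claim. Its tables are divided into a \emph{commitment} and a \emph{proof}, and it has two properties.
\begin{enumerate}
\item \emph{Completeness.} Each object has a commitment under which every claim true of the object has a proof that is always accepted.
\item \emph{Binding.} For each constant $\eps>0$, every commitment has a list of at most $|\F|^{\eps t}$ objects such that, if a claim is $\eps$-true of no listed object, then every proof is accepted with negligible probability.
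\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:scheme}
Fix constants $M\ge2$ and $\Delta$. Let the objects be tuples $R=(R_u)_{u\in[t]}$ of $M$-variate polynomials over $\F$ of degree at most $d$. A claim specifies points $z_{u,c}\in\F^M$ and values $y_{u,c}\in\F$, for $u\in[t]$ and $c\in[\Delta]$. It is $\eps$-true of $R$ if all but $\eps t$ nodes $u$ satisfy $R_u(z_{u,c})=y_{u,c}$ for every $c$. There is a commitment scheme for these claims with $1+17(\Delta+1)$ queries.
\end{theorem}

When we supply a commitment or proof \emph{for each value} of some random variable, we mean that the variable is added to the addresses of the corresponding tables. The variable will always be uniform, and subroutines use fresh coins and their own tables, so smoothness is preserved. All queries are made even if an earlier check has failed. Every alphabet symbol is interpreted as some value of the expected type.

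\subsection{Verifier description}

We start from a constraint system with few nodes and long words, constructed in Appendix~\ref{app:words}.

\begin{lemma}\label{lem:words}
There are absolute constants $q_0,\Delta_0,c_0$ and $\kappa>0$ for which the following can be done in polynomial time. Given a 3CNF formula with $m$ clauses and an integer $L\le m^{1/4}$, construct $t$ nodes, where $m/L\le t\le(m/L)\log^{c_0}m$. Each node has $q_0$ words of $2L^3$ Boolean variables, and a circuit of size $O(L^3)$ on these words. There are also equality constraints between words, at most $\Delta_0$ per word. If the formula is satisfiable, some assignment satisfies all circuits and equalities. Otherwise every assignment violates at least $\kappa t$ of them.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
Apply Lemma~\ref{lem:words} with $L=\lceil\log^{C+c_0+1}m\rceil$. We arithmetize each node in the usual way~\cite{BS08}. Let $I\subseteq\F$ have size $b$ and contain $0$ and $1$. For a large enough constant $h=h(C)$, the circuit of node $u$ can be written as a 3CNF formula with variables indexed by $I^h$. We store its $i$th word in a slab $\{\iota_i\}\times I^{h-1}$, with the same layout for all words, and its auxiliary variables in one further slab.

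Let $h'=3h+3$. Let $\Phi_u$ be the polynomial of individual degree less than $b$ that indicates, for $\zeta=(\zeta_1,\zeta_2,\zeta_3,s_1,s_2,s_3)\in I^{h'}$, whether $\bigvee_j(\text{variable }\zeta_j\text{ equals }s_j)$ is a clause of this formula. Let $Z(\zeta)\in\F^{h'}$ be obtained by applying $\sigma\mapsto\prod_{\iota\in I}(\sigma-\iota)$ to each coordinate. Put $M=2h'$ and $d=2h'b+1$. For a polynomial $R_u(\zeta,\upsilon)$ on $\F^{h'}\times\F^{h'}$, write $A_u(\zeta_1)=R_u((\zeta_1,0,\dots,0),0)$. Consider the identities
\begin{align}
\Phi_u(\zeta)\prod_{j=1}^3\bigl(A_u(\zeta_j)-s_j\bigr)&=R_u(\zeta,Z(\zeta))-R_u(\zeta,0),\label{eq:node}\\
A_u(\iota_i,\rho)&=A_{u'}(\iota_{i'},\rho).\label{eq:edge}
\end{align}
There is one identity~\eqref{eq:node} for each node, and one identity~\eqref{eq:edge}, in $\rho\in\F^{h-1}$, for each equality between word $i$ of $u$ and word $i'$ of $u'$.

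The verifier picks an independent random point for each identity. Checking the identities there takes at most $\Delta=5+q_0\Delta_0$ values of each $R_u$. It reads all these values from one table, addressed by the random points, and checks the identities. It then verifies the values by Theorem~\ref{thm:scheme}, with a single commitment and a proof for each choice of the random points. This verifier is smooth, its number of queries is an absolute constant, and its width is at most some $\ell=\Theta(bt)\le m/\log^Cm$.

If the formula is satisfiable, let $A_u$ be the low-degree extension of a satisfying assignment of node $u$, with unused variables set to $0$. Then~\eqref{eq:edge} holds. The left side of~\eqref{eq:node} vanishes on $I^{h'}$, so division writes it as $\sum_iZ(\zeta)_iB_i(\zeta)$ with $\deg B_i\le2h'b$. Taking $R_u=A_u(\zeta_1)+\sum_i\upsilon_iB_i(\zeta)$ gives value $1$.

If the formula is unsatisfiable, apply binding with $\eps=\kappa/(4\Delta)$, and fix a listed tuple $R$. Read an assignment from the values of $A_u$ on $I^h$, replacing non-Boolean values by $0$. The right side of~\eqref{eq:node} always vanishes on $I^{h'}$. Thus~\eqref{eq:node} implies that the circuit of $u$ is satisfied, and~\eqref{eq:edge} implies the corresponding equality. So at least $\kappa t$ identities fail as polynomial identities, and each has degree $O(b^2)$.

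If the checks pass and the claim is $\eps$-true of $R$, then at least $\kappa t-\Delta\eps t=3\kappa t/4$ failing identities hold at their random points. By Schwartz--Zippel and independence, this has probability at most $2^{\Delta t}|\F|^{-(3/4-o(1))\kappa t}$. The sum over the list is negligible. By binding, so is the probability of accepting a claim that is $\eps$-true of no listed tuple.
\end{proof}

\section{Details of our commitment schemes}\label{sec:details}

We build three schemes, each calling the previous one. This section gives the verifiers and their completeness. Binding is proved in Section~\ref{sec:analysis}.

\subsection{Permutations}\label{sec:perm}

The objects are permutations $\pi$ of $[K]$, where $K=\Theta(bt)$. A claim consists of four pairs $(a_j,a'_j)$ of strings in $\bits^K$. It is $\eps$-true of $\pi$ if $\dist(a'_j,a_j\circ\pi)\le\eps K$ for all $j$.

For strings $a,x,\theta$ and a bit $c$, let $x[a,c,\theta]$ be the string that equals $x$ at positions where $a$ equals $c$, and equals $\theta$ elsewhere. The subroutine $\Link(a,a';x,x')$ has two tables $U_0,U_1:\bits^K\to\bits^K$. It picks a uniform $\theta$ and checks, for both values of $c$, that $U_c(x[a,c,\theta])$ agrees with $x'$ at all positions where $a'$ equals $c$.

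The verifier has four further tables $f,g,g_0,g_1$. It picks uniform $x,y,s\in\bits^K$, reads $x'=f(x)$ and $y'=g(y)$, and makes the following checks.
\begin{enumerate}
\item[(P1)] $g_0(s)+g_1(s+y')=y$.
\item[(P2)] $\Link(x,x';y,y')$.
\item[(P3)] $\Link(a_j,a'_j;x,x')$ for $j=1,\dots,4$.
\end{enumerate}
There are $14$ queries, each with a uniform address. All tables belong to the commitment. For completeness, let $g_0$ and $g_1$ be $z\mapsto z\circ\pi^{-1}$, and let every other table be $z\mapsto z\circ\pi$.

\subsection{Univariate polynomials}\label{sec:uni}

The objects are tuples $w=(w_u)_{u\in[t]}$ of univariate polynomials of degree at most $d$. A claim gives each node a message $(\tau,y,\tau',y')\in\F^4$, asserting that $w_u(\tau)=y$ and $w_u(\tau')=y'$. It is $\eps$-true if at most $\eps t$ messages are false.

Let $\Gamma=\mathrm{SL}_2(\mathbb Z/p)$, with $p$ prime and $30b\le|\Gamma|=O(b)$, and let $\sigma_1,\sigma_2$ be its two elementary generators. These Cayley graphs are expanders~\cite{Lub94}. So there is an absolute $\kappa_1>0$ such that, in any coloring of $\Gamma$ where $i$ elements lack a most popular color, at least $\kappa_1i$ pairs $(j,j\sigma_s)$ are bichromatic.

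Choose a code $\Enc:\F^4\to\bits^\Gamma$ in which each codeword has distance at least $|\Gamma|/4$ from every left translate of every other codeword. A greedy choice works, because each codeword excludes at most $|\Gamma|2^{0.82|\Gamma|}$ strings. Identify $[K]$ with $[t]\times\Gamma$, and define permutations $\rho_s(u,j)=(u,j\sigma_s)$ for $s=1,2$.

The commitment consists of a permutation commitment and a one-cell table describing a sorted sequence $\bar w_1,\dots,\bar w_t$ of polynomials. By~\eqref{eq:params}, the multiplicities in such a sequence take only $O(\sqrt t\log t)$ bits. The proof consists of a one-cell table holding pairs $(\bar\tau_v,\bar\tau'_v)_{v\in[t]}$ of field elements, and a table $W:\bits^K\to\bits^K$.

The verifier reads the two cells, picks a uniform $z\in\bits^K$, and reads $z'=W(z)$. It forms the strings
\[
a(v,\cdot)=\Enc\bigl(\bar\tau_v,\bar w_v(\bar\tau_v),\bar\tau'_v,\bar w_v(\bar\tau'_v)\bigr),\qquad a'(u,\cdot)=\Enc(\text{message of }u),
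\]
and runs the permutation verifier on the pairs
\[
(a,a'),\quad(z,z'),\quad(z\circ\rho_1,\,z'\circ\rho_1),\quad(z\circ\rho_2,\,z'\circ\rho_2).
\]
This takes $17$ queries. For completeness, choose a permutation $\phi$ with $w_u=\bar w_{\phi(u)}$, and commit to $\pi(u,j)=(\phi(u),j)$, which commutes with $\rho_1$ and $\rho_2$. Put the two evaluation points of node $u$ at index $\phi(u)$, and let $W(z)=z\circ\pi$.

\subsection{Multivariate polynomials}\label{sec:multi}

We now describe the scheme of Theorem~\ref{thm:scheme}. Fix an affine parametrization of every line in $\F^M$. The commitment consists of a table $P:(\F^M)^t\to\F^t$, and a univariate commitment for each tuple $l=(l_u)_{u\in[t]}$ of lines. The verifier picks a uniform $x=(x_u)_{u\in[t]}$, reads $P(x)$, and makes the following checks.
\begin{enumerate}
\item[(M1)] Pick independent uniform lines $l_u$ through the points $x_u$. Using the commitment for $l$, verify that the $u$th polynomial has value $P(x)_u$ at the parameter of $x_u$. (The message repeats this one evaluation twice.)
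\item[(M2)] For each $c\in[\Delta]$, pick a uniform $\tau\in(\F\setminus\{0\})^t$ and put $v_u=(x_u-z_{u,c})/\tau_u$. The proof contains, separately for each $c$, a univariate commitment for each $v$. Using it, verify that the $u$th polynomial has value $y_{u,c}$ at $0$ and value $P(x)_u$ at $\tau_u$.
\end{enumerate}
The proof also contains the $\Delta+1$ univariate proofs for each joint value of $x$, $l$ and the vectors $\tau$. Note that $v$ is uniform whatever the claim is, so the verifier is smooth. It makes $1+17(\Delta+1)$ queries. For completeness, let $P(x)=R(x):=(R_u(x_u))_u$, and commit to the restrictions of $R_u$ to $l_u$ and to $\tau\mapsto z_{u,c}+\tau v_u$.

\section{Performance guarantee of our commitment schemes: binding}\label{sec:analysis}

\subsection{Binding for permutations}

The next lemma is the heart of the construction. Fix the tables of Section~\ref{sec:perm}. Call $x$ \emph{$\eta$-good} if (P1) and (P2) both pass with probability at least $2^{-\eta K}$ over their remaining coins $(y,s,\theta)$.

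\begin{lemma}\label{lem:rigid}
For every $\eps>0$ there is $\eta>0$ such that the following holds for large $K$. Every set $\mathcal X$ of $\eta$-good strings with density at least $2^{-\eta K}$ contains a set of density at least $2^{-\eps K}$ on which $f(x)=x\circ\pi+z$, for a fixed permutation $\pi$ and string $z$.
\end{lemma}
\begin{proof}
Let $\gamma>0$ be a small constant with $\gamma^{-2}$ an integer, and put $\eta=\gamma^4$. All implied constants below are absolute.

\emph{Step 1: common neighborhoods.}
We use dependent random choice~\cite{FS11}. Draw $\gamma^{-2}$ independent triples $(y,s,\theta)$, and keep the strings of $\mathcal X$ that pass with all of them. The expected number kept is at least $2^{K-2\gamma^2K}$. Call a pair of distinct strings \emph{bad} if the triples on which both pass have density less than $2^{-2\gamma^2K}$. A bad pair is kept with probability less than $2^{-2K}$, so fewer than one is kept in expectation. Delete one string from each bad pair kept. For some outcome, what remains is a set $\mathcal U\subseteq\mathcal X$ of density at least $2^{-3\gamma^2K}$ with no bad pair.

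\emph{Step 2: $f$ nearly preserves all distances in $\mathcal U$.}
Let $x_1\ne x_2$ lie in $\mathcal U$. Fix $(s,\theta)$ so that the strings $y$ passing with both have density at least $2^{-2\gamma^2K}$, and let $y$ be uniform among them. By (P1), $y'=g(y)$ determines $y$. Hence
\[
\Ent(y')=\Ent(y)\ge K-2\gamma^2K.
\]
For bits $c_1,c_2$, let $A_i$ be the set of positions where $x_i$ equals $c_i$, and let $B_i$ be the set where $f(x_i)$ equals $c_i$. By (P2), the restriction $y'_{B_1\cap B_2}$ is a function of $y_{A_1}$, and it is also a function of $y_{A_2}$. Its entropy is therefore at most their mutual information:
\[
|B_1\cap B_2|-2\gamma^2K\le\Ent(y'_{B_1\cap B_2})\le\Ent(y_{A_1})+\Ent(y_{A_2})-\Ent(y_{A_1\cup A_2})\le|A_1\cap A_2|+2\gamma^2K.
\]
Summing over $c_1\ne c_2$, and separately over $c_1=c_2$, gives
\begin{equation}\label{eq:isometry}
\bigl|\dist(f(x_1),f(x_2))-\dist(x_1,x_2)\bigr|\le8\gamma^2K.
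\end{equation}

\emph{Step 3: extension to the cube.}
For $x\in\bits^K$, let $x^*$ be a nearest point of $\mathcal U$, and put $F(x)=f(x^*)$. Let $\mu=\E\dist(x,x^*)$ for uniform $x$. By the bounded differences inequality, $\mathcal U$ has density at most $e^{-2\mu^2/K}$, so $\mu=O(\gamma K)$. Together with~\eqref{eq:isometry}, this shows that for every coupling of two uniform strings $x,\tilde x$,
\begin{equation}\label{eq:coupling}
\E\dist(F(x),F(\tilde x))=\E\dist(x,\tilde x)\pm O(\gamma K).
\end{equation}

\emph{Step 4: finding the permutation.}
Let $W_j$ be the Fourier weight of $(-1)^{F_i}$ on level $j$, averaged over $i\in[K]$. Applying~\eqref{eq:coupling} to independent strings gives $W_0=O(\gamma)$. Applying it when each bit is flipped with probability $1/4$ gives $\sum_j2^{-j}W_j\ge1/2-O(\gamma)$. Since $\sum_jW_j=1$, it follows that $W_1\ge1-O(\gamma)$.

The theorem of Friedgut, Kalai and Naor~\cite{FKN02} says that a $\pm1$-valued function with weight $1-\alpha$ on level one differs from a coordinate function or its negation on an $O(\alpha)$ fraction of inputs. Applying it to each $F_i$, we obtain a map $\pi:[K]\to[K]$ and a string $z_0$ with
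\begin{equation}\label{eq:fkn}
\E\dist(F(x),x\circ\pi+z_0)=O(\gamma K).
\end{equation}
Flipping all coordinates outside the image of $\pi$ does not change $x\circ\pi$. By~\eqref{eq:coupling} and~\eqref{eq:fkn}, there are only $O(\gamma K)$ such coordinates. So we can change $O(\gamma K)$ values to make $\pi$ a permutation, and~\eqref{eq:fkn} still holds.

\emph{Step 5: return to $\mathcal U$.}
By Markov's inequality, for at least half of all $x$, both $\dist(x,x^*)$ and $\dist(f(x^*),x^*\circ\pi+z_0)$ are $O(\gamma K)$. Let $\mathrm{Vol}$ be the volume of a Hamming ball of this radius. These strings $x$ yield at least $2^{K-1}/\mathrm{Vol}$ distinct points $x^*$. Among those, at least $2^{K-1}/\mathrm{Vol}^2$ have the same value $z=f(x^*)+x^*\circ\pi$. For small enough $\gamma$, this number is at least $2^{K-\eps K}$.
\end{proof}

\begin{lemma}\label{lem:permbinding}
The permutation scheme is binding.
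\end{lemma}
\begin{proof}
Since $K=\Theta(bt)$, it suffices to find a list of size $2^{\eps K}$. Apply Lemma~\ref{lem:rigid} repeatedly with parameter $\eps/4$, removing each set found. We obtain at most $2^{\eps K/4}$ pairs $(\pi,z)$, such that the good strings satisfying none of the equations $f(x)=x\circ\pi+z$ have density less than $2^{-\eta K}$. List these permutations. The verifier accepts while $x$ satisfies none of the equations with probability at most $2\cdot2^{-\eta K}$.

Suppose that the claim is $\eps$-true of no listed permutation, and fix $(\pi,z)$. For some $j$ and $c$, the set $J=\{i:a'_j(i)=c\ne a_j(\pi(i))\}$ has size greater than $\eps K/2$. If $f(x)=x\circ\pi+z$ and (P3) passes, then the answer at address $x[a_j,c,\theta]$ equals $x(\pi(i))+z(i)$ at every $i\in J$. This address is independent of the $|J|$ distinct bits $x(\pi(i))$. The event therefore has probability at most $2^{-\eps K/2}$. A union bound over the pairs $(\pi,z)$ finishes the proof.
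\end{proof}

\subsection{Binding for univariate polynomials}

\begin{lemma}\label{lem:unibinding}
The univariate scheme is binding.
\end{lemma}
\begin{proof}
Given $\eps$, let $\mu>0$ be a sufficiently small constant and put $\eps_1=\mu/48$. By Lemma~\ref{lem:permbinding}, we have a list of at most $2^{\eps_1K}$ permutations, outside which no claim can be verified to accuracy $\eps_1$. Call $\pi$ \emph{aligned} if, for both $s$, the maps $\pi\circ\rho_s$ and $\rho_s\circ\pi$ differ on at most $\mu K$ points.

Suppose that the four pairs are $\eps_1$-true of $\pi$. By the triangle inequality, for both $s$,
\begin{equation}\label{eq:commute}
\dist(z\circ\pi\circ\rho_s,\ z\circ\rho_s\circ\pi)\le2\eps_1K.
\end{equation}
If $\pi$ is not aligned, then for some $s$ more than $\mu K$ of the pairs $(\pi(\rho_s(i)),\rho_s(\pi(i)))$ consist of distinct points. Each point lies in at most two pairs, so at least $\mu K/3$ of these pairs are disjoint. Hoeffding's inequality bounds the probability of~\eqref{eq:commute} over $z$ by $e^{-\mu K/24}$. The sum over the list is negligible. Thus, if the claim is accepted with more than negligible probability, some aligned listed $\pi$ satisfies $\dist(a',a\circ\pi)\le\eps_1K$.

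For an aligned $\pi$, give $(u,j)$ the color $(v,j'j^{-1})$, where $\pi(u,j)=(v,j')$. Wherever $\pi$ commutes with $\rho_s$, the points $(u,j)$ and $(u,j\sigma_s)$ have the same color. Let $(\phi(u),\alpha_u)$ be a most popular color in $\{u\}\times\Gamma$. By expansion, $\pi(u,j)=(\phi(u),\alpha_uj)$ for all but $2\mu K/\kappa_1$ points. Our list consists of the tuples $(\bar w_{\phi(u)})_u$, one for each aligned listed $\pi$. It depends only on the commitment.

If the message of $u$ is false of $\bar w_{\phi(u)}$, then it differs from the message encoded in $a(\phi(u),\cdot)$. Hence $a'(u,j)\ne a(\phi(u),\alpha_uj)$ for at least $|\Gamma|/4$ values of $j$. When $\dist(a',a\circ\pi)\le\eps_1K$, the number of such nodes is at most $4(\eps_1+2\mu/\kappa_1)t$. For small $\mu$, this is at most $\eps t$, and the list has size at most $|\F|^{\eps t}$.
\end{proof}

\subsection{Binding for multivariate polynomials}

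A \emph{lines table} $w$ assigns to each tuple $l$ of lines a tuple $w^l=(w^l_u)_u$, where $w^l_u$ is a polynomial of degree at most $d$ on $l_u$. The polynomial $w^l_u$ may depend on all of $l$. Write $w^l(x)=(w^l_u(x_u))_u$, where $(x,l)$ is distributed as in (M1). A \emph{product function} is a map $x\mapsto(f_u(x_u))_u$, with arbitrary $f_u:\F^M\to\F$. Our first task is to remove the dependence between nodes.

\begin{lemma}\label{lem:product}
For every $\eps>0$ there is $\delta>0$ such that the following holds. If a set $\mathcal X$ and a lines table $w$ satisfy $\Pr[x\in\mathcal X,\ w^l(x)=P(x)]\ge|\F|^{-\delta t}$, then some product function $f$ satisfies $\Pr[x\in\mathcal X,\ f(x)=P(x)]\ge|\F|^{-\eps t}$.
\end{lemma}
\begin{proof}
Assume $\eps<1$, and put $\gamma=\eps/(3M+3)$ and $\delta=\gamma^2/(2M)$. For each node choose $M$ independent uniform nonzero directions. They define $M$ tuples of lines through each $x$. Let $\mathcal Y$ be the set of $x\in\mathcal X$ for which $w^l(x)=P(x)$ on all $M$ tuples. By convexity, its expected density is at least $|\F|^{-M\delta t}$.

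Let $S_0$ be the set of nodes whose directions are linearly dependent. Each node lies in $S_0$ with probability at most $2/|\F|$, so $\Pr[|S_0|>\gamma t]\le2^t(2/|\F|)^{\gamma t}$. We may therefore fix directions for which $|S_0|\le\gamma t$ and $\mathcal Y$ has density at least $|\F|^{-\gamma^2t}$.

Let $x$ be uniform in $\mathcal Y$, put $a=P(x)$, and measure entropy in base $|\F|$. Fix a set of nodes $S\supseteq S_0$. For $u\notin S$, write $x_u$ in the basis of its directions. Let $X^j$ collect the $j$th coordinates of these points, and let $X^{-j}$ collect the others. The pair $(x_S,X^{-j})$ determines the $j$th tuple of lines, and hence determines $a_S$. Therefore
\[
\Ent(x\mid x_S,a_S)\ge\sum_{j=1}^M\Ent(X^j\mid x_S,a_S,X^{-j})=\sum_{j=1}^M\Ent(X^j\mid x_S,X^{-j})\ge M(t-|S|-\gamma^2t).
\]
Since $\Ent(x\mid x_S)\le M(t-|S|)$ and $a$ is a function of $x$, we conclude that
\begin{equation}\label{eq:entropy}
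\Ent(a_S\mid x_S)\le M\gamma^2t\qquad\text{for all }S\supseteq S_0.
\end{equation}

Take $S=S_0\cup\{u_1,\dots,u_s\}$, with $s=\lceil\gamma t\rceil$ independent uniform nodes. The left side of~\eqref{eq:entropy} is at least $\sum_i\Ent(a_{u_i}\mid x_S,a_{S_0},(a_{u_j})_{j\ne i})$, and these $s$ terms have equal expectation. So we can fix $S'=S_0\cup\{u_1,\dots,u_{s-1}\}$ such that $\Pi=(x_{S'},a_{S'})$ satisfies
\[
\sum_{u\in[t]}\Ent(a_u\mid x_u,\Pi)\le M\gamma t,\qquad\Ent(\Pi)\le2(M+1)\gamma t.
\]

Now sample a value $\Pi_0$ from the distribution of $\Pi$. For each $u$ and each $\zeta\in\F^M$, independently sample $f_u(\zeta)$ from the distribution of $a_u$ given $x_u=\zeta$ and $\Pi=\Pi_0$ (arbitrarily if this is undefined). Write $p$ for the relevant probability mass functions. For fixed $x\in\mathcal Y$, we have $f(x)=a$ with probability at least $p(\Pi)\prod_up(a_u\mid x_u,\Pi)$. By Jensen's inequality, the average of this expression over $\mathcal Y$ is at least $|\F|^{-(3M+2)\gamma t}$. Hence some $f$ agrees with $P$ on a subset of $\mathcal Y$ of density at least $|\F|^{-(3M+3)\gamma t}$.
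\end{proof}

For a single node we use the low-degree test in the following form, derived in Appendix~\ref{app:ldt}.

\begin{lemma}\label{lem:ldt}
Let $\eta>0$ be a sufficiently small constant. Every $f:\F^M\to\F$ has a list of at most $|\F|^\eta$ polynomials of degree at most $d$ with the following property. Call a point \emph{unexplained} if no listed polynomial agrees with $f$ there. For every assignment of polynomials of degree at most $d$ to lines, a random point on a random line is unexplained, and has its $f$-value matched by the line's polynomial, with probability at most $|\F|^{-\eta/2}$.
\end{lemma}

\begin{lemma}\label{lem:decode}
For every $\eps>0$ there is $\delta>0$ such that the following holds. For every $P$ and every lines table $w$, there is a list of at most $|\F|^{\eps t}$ tuples $R$ of polynomials of degree at most $d$ with
\[
\Pr[\,w^l(x)=P(x),\text{ and }P(x)\ne R(x)\text{ for all listed }R\,]\le|\F|^{-\delta t}.
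\]
\end{lemma}
\begin{proof}
Let $\eta\le\eps/4$ be small. Apply Lemma~\ref{lem:product} repeatedly with parameter $\eta^2/4$, each time to the set of points not yet matched. We obtain at most $|\F|^{\eta^2t/4}$ product functions such that, except with negligible probability, $w^l(x)=P(x)$ implies $P(x)=f(x)$ for one of them. Apply Lemma~\ref{lem:ldt} to each component $f_u$ of each of these functions.

Fix $f$ and a set $S$ of at least $\eta t$ nodes. Consider the event that every $u\in S$ has $x_u$ unexplained and $w^l_u(x_u)=f_u(x_u)$. Given $l$, the points $x_u$ are independent. The probability for node $u$ is at most its maximum over all polynomials on $l_u$, and this maximum depends only on $l_u$. The lines are independent too, so the event has probability at most $|\F|^{-\eta^2t/2}$. The sum over $f$ and $S$ is negligible.

For each $f$, list all tuples in which at most $\eta t$ components are arbitrary constants and every other component comes from the list of $f_u$. Outside the events just bounded, $w^l(x)=P(x)$ implies that one of these tuples agrees with $P$ at $x$. Their number is at most $|\F|^{\eta^2t/4}\,2^t\,|\F|^{2\eta t}\le|\F|^{\eps t}$.
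\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
It remains to show that the scheme of Section~\ref{sec:multi} is binding. Given $\eps$, put $\eps_1=\eps/(10\Delta)$. Let $\delta_1$ be given by Lemma~\ref{lem:decode} for $\eps_1$, and put $\eps_2=\min\{\eps_1,\delta_1\}/6$.

Apply Lemma~\ref{lem:unibinding} with parameter $\eps_2$ to the commitment for each $l$. Enlarge each list by allowing up to $\eps_2t$ components to be replaced by constants. The lists then have size at most $|\F|^{3\eps_2t}$, and by numbering their entries we obtain that many lines tables. Except with negligible probability, if (M1) passes then $w^l(x)=P(x)$ for one of these tables.

Let $\mathcal L$ be the union of the lists that Lemma~\ref{lem:decode} gives for these tables. It depends only on the commitment, and $|\mathcal L|\le|\F|^{2\eps_1t}$. Since $3\eps_2\le\delta_1/2$, it is negligibly likely that (M1) passes while $P(x)\ne R(x)$ for all $R\in\mathcal L$.

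Now fix a claim that is $\eps$-true of no $R\in\mathcal L$, and fix a proof. Apply Lemma~\ref{lem:unibinding} with parameter $\eps_1$ to the commitment for each $c$ and $v$. Except with negligible probability, if (M2) passes then for each $c$ some tuple $w$ on the corresponding list satisfies
\begin{equation}\label{eq:open}
w_u(0)=y_{u,c}\quad\text{and}\quad w_u(\tau_u)=P(x)_u\qquad\text{for all but }\eps_1t\text{ nodes}.
\end{equation}

For each $R\in\mathcal L$, choose $c$ such that $R_u(z_{u,c})\ne y_{u,c}$ for at least $10\eps_1t$ nodes. In the check for this $c$, the vectors $v$ and $\tau$ are independent, and $x_u=z_{u,c}+\tau_uv_u$. Fix $v$ and a listed $w$. Suppose that~\eqref{eq:open} holds and $P(x)=R(x)$. Then for at least $9\eps_1t$ nodes, the polynomials $w_u(\tau)$ and $R_u(z_{u,c}+\tau v_u)$ differ at $0$ but agree at $\tau_u$. The probability of this is at most
\[
2^t\Bigl(\frac d{|\F|-1}\Bigr)^{9\eps_1t}\le|\F|^{-8\eps_1t}.
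\]
Summing over the at most $|\F|^{3\eps_1t}$ choices of $R$ and $w$ shows that the claim is accepted with negligible probability.
\end{proof}

\section{Discussion and Future Directions}\label{sec:discussion}

Our hardness results begin at a large constant stretch, and we have not tried to optimize it. They say nothing about $k=3$ or $k=4$, where LP rounding does beat greedy. For large $k$, they leave room for an algorithm that matches what greedy would achieve with stretch $k+O(1)$.

It would be good to weaken Hypothesis~\ref{hyp}. Permutations supply one logarithmic factor of compression, and the low-degree test raises this factor to a constant power. To use Weak ETH, one would need a scheme of width $O(K)$ that commits to $K^{1+\Omega(1)}$ bits. Theorem~\ref{thm:reduction} would apply to the resulting verifier unchanged.

Finally, the question in~\cite{CDK12} about the hardness of \textsc{Lowest Degree 2-Spanner} is not settled by our methods. That problem, like \textsc{Smallest $m$-Edge Subgraph} and \textsc{Densest $k$-Subgraph}, has constraints on only two choices at a time. Our reduction relies on long paths to combine many queries. We do not know whether the commitment schemes can be implemented with two.

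{\small
\begin{thebibliography}{BBMRY13}
\setlength{\itemsep}{0pt}

\bibitem[ADD+93]{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9:81--100, 1993.

\bibitem[AS03]{AS03} S.~Arora and M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica}, 23(3):365--426, 2003.

\bibitem[BBM+13]{BBMRY13} P.~Berman, A.~Bhattacharyya, K.~Makarychev, S.~Raskhodnikova, and G.~Yaroslavtsev. Approximation algorithms for spanner problems and directed Steiner forest. \emph{Inf. Comput.}, 222:93--107, 2013.

\bibitem[BGJ+09]{BGJRW09} A.~Bhattacharyya, E.~Grigorescu, K.~Jung, S.~Raskhodnikova, and D.~P. Woodruff. Transitive-closure spanners. In \emph{SODA}, 2009.

\bibitem[BGLR93]{BGLR93} M.~Bellare, S.~Goldwasser, C.~Lund, and A.~Russell. Efficient probabilistically checkable proofs and applications to approximations. In \emph{STOC}, 1993.

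\bibitem[BRS11]{BRS11} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. In \emph{FOCS}, 2011.

\bibitem[BS08]{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 38(2):551--607, 2008.

\bibitem[CDK12]{CDK12} E.~Chlamt\'a\v{c}, M.~Dinitz, and R.~Krauthgamer. Everywhere-sparse spanners via dense subgraphs. In \emph{FOCS}, 2012. arXiv:1205.0144.

\bibitem[CFG+17]{CFG17} M.~Cygan, F.~V. Fomin, A.~Golovnev, A.~S. Kulikov, I.~Mihajlin, J.~Pachocki, and A.~Soca{\l}a. Tight lower bounds on graph embedding problems. \emph{J. ACM}, 64(3), 2017.

\bibitem[DFK+11]{DFKRS11} I.~Dinur, E.~Fischer, G.~Kindler, R.~Raz, and S.~Safra. PCP characterizations of NP: toward a polynomially-small error-probability. \emph{Comput. Complexity}, 20(3):413--504, 2011.

\bibitem[DHK15]{DHK15} I.~Dinur, P.~Harsha, and G.~Kindler. Polynomially low error PCPs with polyloglog $n$ queries via modular composition. In \emph{STOC}, 2015.

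\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 54(3), 2007.

\bibitem[DKR16]{DKR16} M.~Dinitz, G.~Kortsarz, and R.~Raz. Label cover instances with large girth and the hardness of approximating basic $k$-spanner. \emph{ACM Trans. Algorithms}, 12(2), 2016.

\bibitem[DNZ20]{DNZ20} M.~Dinitz, Y.~Nazari, and Z.~Zhang. Lasserre integrality gaps for graph spanners and related problems. In \emph{WAOA}, 2020.

\bibitem[DZ16]{DZ16} M.~Dinitz and Z.~Zhang. Approximating low-stretch spanners. In \emph{SODA}, 2016.

\bibitem[EP07]{EP07} M.~Elkin and D.~Peleg. The hardness of approximating spanner problems. \emph{Theory Comput. Syst.}, 41(4):691--729, 2007.

\bibitem[Erd64]{Erd64} P.~Erd\H{o}s. Extremal problems in graph theory. In \emph{Theory of Graphs and its Applications}, pages 29--36, 1964.

\bibitem[Fei98]{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45(4):634--652, 1998.

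\bibitem[FKN02]{FKN02} E.~Friedgut, G.~Kalai, and A.~Naor. Boolean functions whose Fourier transform is concentrated on the first two levels. \emph{Adv. Appl. Math.}, 29(3):427--437, 2002.

\bibitem[FS11]{FS11} J.~Fox and B.~Sudakov. Dependent random choice. \emph{Random Struct. Algorithms}, 38:68--99, 2011.

\bibitem[GLR+24]{GLRSW24} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Parameterized inapproximability hypothesis under exponential time hypothesis. In \emph{STOC}, 2024.

\bibitem[HKSS24]{HKSS24} P.~Harsha, M.~Kumar, R.~Saptharishi, and M.~Sudan. An improved line-point low-degree test. In \emph{FOCS}, 2024. arXiv:2311.12752.

\bibitem[Kil88]{Kil88} J.~Kilian. Founding cryptography on oblivious transfer. In \emph{STOC}, 1988.

\bibitem[Kil92]{Kil92} J.~Kilian. A note on efficient zero-knowledge proofs and arguments. In \emph{STOC}, 1992.

\bibitem[Kor01]{Kor01} G.~Kortsarz. On the hardness of approximating spanners. \emph{Algorithmica}, 30(3):432--450, 2001.

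\bibitem[Lub94]{Lub94} A.~Lubotzky. \emph{Discrete Groups, Expanding Graphs and Invariant Measures}. Birkh\"auser, 1994.

\bibitem[LUW95]{LUW95} F.~Lazebnik, V.~A. Ustimenko, and A.~J. Woldar. A new series of dense graphs of high girth. \emph{Bull. Amer. Math. Soc.}, 32(1):73--79, 1995.

\bibitem[MIT26]{MIT26} MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, and J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem[Ope26]{Ope26} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.

\bibitem[PY91]{PY91} C.~H. Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.}, 43(3):425--440, 1991.

\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3):763--803, 1998.

\bibitem[Spi96]{Spi96} D.~A. Spielman. Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans. Inf. Theory}, 42(6):1723--1731, 1996.

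\end{thebibliography}
}

\appendix

\section{Packing constraints into long words}\label{app:words}

We use the quasi-linear assignment tester of Ben-Sasson--Sudan and Dinur~\cite{BS08,Din07}. In polynomial time, it turns a circuit of size $S$ into $S\log^{O(1)}S$ constraints, each on $q_0=O(1)$ Boolean variables, which are inputs of the circuit or auxiliary variables. Every accepted input extends to an assignment satisfying all constraints. If an input has relative distance at least $\alpha$ from all accepted inputs, then each of its extensions violates an $\Omega(\alpha)$ fraction of the constraints.

\begin{proof}[Proof of Lemma~\ref{lem:words}]
Split the variables into $L$ rows of length $m'=\lceil3m/L\rceil$. Group the clauses by the ordered triple of rows they use, and cut each group into \emph{batches} of at most $m'$ clauses. There are at most $2L^3$ batches. Given its three rows, a batch has a description of $O(m'\log m)$ bits. Pad rows and descriptions to a common length. Let $E$ be a systematic binary code for this length, with constant relative distance and linear-size encoding circuits~\cite{Spi96}.

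Consider the circuit that takes four blocks, and accepts if they are the encodings of a batch description and of three rows that satisfy this batch. Using sorting networks, it has size $m'\log^{O(1)}m$. Apply the assignment tester to get constraints $\psi_1,\dots,\psi_t$, repeating the whole list if necessary so that $t\ge m/L$.

We run this one tester on all batches at once. For each position of $E$, create a vector variable holding that position of all $L$ encoded rows. For each auxiliary variable of the tester, create a vector variable holding its value for every batch. Node $u$ gets a private word for each vector variable that $\psi_u$ needs. Its circuit checks $\psi_u$ for every batch, with the encoded descriptions hardwired, and has size $O(L^3)$. Pad the words to length $2L^3$, and add dummy words if there are fewer than $q_0$. As in~\cite{PY91}, put equality constraints on the edges of a constant-degree expander connecting the copies of each vector variable. Completeness is immediate.

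Suppose that the formula is unsatisfiable, and that an assignment violates $j$ circuits and equalities. Give each vector variable the most popular value among its copies. By expansion this changes $O(j)$ words, so $O(j)$ circuits are now violated. The vector variables define a purported encoding of each row. Decode each to a nearest codeword. The decoded assignment violates some batch.

Every accepted input of the four-block circuit therefore differs, in some block, from the four codewords nearest to the tester's input for this batch. In that block it is at least half the minimum distance of $E$ away from the tester's input. So $\Omega(t)$ constraints $\psi_u$ fail for this batch, and $j=\Omega(t)$.
\end{proof}

\section{List decoding from the low-degree test}\label{app:ldt}

We use the line-versus-point theorem of Harsha, Kumar, Saptharishi and Sudan~\cite{HKSS24}, which strengthens~\cite{AS03}. It provides an absolute constant $\tau_0>0$ with the following property whenever $\rho>(d/|\F|)^{\tau_0}$. Suppose that polynomials of degree at most $d$ are assigned to the lines of $\F^M$, and that $f:\F^M\to\F$ agrees with them at a random point of a random line with probability at least $3\rho$. Then $f$ agrees with some polynomial of degree at most $d$ on at least a $2\rho$ fraction of $\F^M$. The passage to lists is standard.

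\begin{proof}[Proof of Lemma~\ref{lem:ldt}]
Assume $\eta<\min\{\tau_0,1\}/4$, and put $\rho=2|\F|^{-\eta}$. List all polynomials of degree at most $d$ that agree with $f$ on at least a $\rho$ fraction of the points. Two distinct polynomials agree on at most a $d/|\F|=o(\rho^2)$ fraction. By inclusion--exclusion, the list has size at most $2/\rho$.

Replace $f$ by independent uniform values at the explained points. A fixed polynomial matches at least $\rho|\F|^M$ of the new values with probability at most $2^{-\rho|\F|^M}$, by the Chernoff bound. There are at most $|\F|^{(d+1)^M}$ polynomials, so for some replacement this happens for none of them. On the unexplained points, listed polynomials never agree with $f$, and all others agree with it fewer than $\rho|\F|^M$ times.

The modified function thus has agreement less than $2\rho$ with every polynomial. It therefore agrees with every assignment to lines with probability less than $3\rho\le|\F|^{-\eta/2}$. Since it equals $f$ at the unexplained points, the lemma follows.
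\end{proof}

\end{document}
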